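\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Parameterized Approximation for Capacitated,\\
Matroid and Fair $k$-Median and $k$-Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $(1+2/e)$-approximation for metric $k$-median with
arbitrary hard capacities, and a deterministic $(1+8/e)$-approximation for the
corresponding $k$-means problem. The algorithms run in time
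$2^{k^{O(1)}}N^{O(1)}$ on inputs of length $N$, and violate neither the
capacities nor the bound on the number of centers. The best previous ratios in
fixed-parameter time were $3+\eps$ and $9+\eps$. The new ratios are optimal
under Gap-ETH, which answers a question of Feldmann, Karthik, Lee and
Manurangsi. The same ratios hold under matroid constraints, lower bounds on
cluster sizes, and group fairness constraints. In particular, we close the gap
between $1+2/e$ and $2+\eps$ for matroid median left open by Cohen-Addad,
Gupta, Kumar, Lee and Li. The proof combines transportation duality with a
branch-or-exchange search that approximates many coverage objectives
simultaneously.
\end{abstract}

\section{Introduction}

We are given nonempty finite sets $C$ of clients and $F$ of facilities, a
metric $d$ on $C\cup F$, and an integer $k\le |F|$. We must open at most $k$
distinct facilities and assign each client to an open facility. Assigning $c$
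to $f$ costs $d(c,f)^z$, where $z\ge1$ is a fixed integer, and the goal is to
minimize the total cost. This is \emph{$k$-median} for $z=1$ and
\emph{$k$-means} for $z=2$. In the \emph{capacitated} problem, every facility
has its own upper bound on the number of clients it may serve. We write $N$ for
the input length. An algorithm is \emph{FPT} if it runs in time $g(k)N^{O(1)}$
for a computable function $g$.

\subsection{Previous results}

Without capacities, Cohen-Addad, Gupta, Kumar, Lee and Li~\cite{CGKLL} gave FPT
algorithms with ratios $1+2/e+\eps$ for $k$-median and $1+8/e+\eps$ for
$k$-means. They also proved a matching lower bound~\cite[Theorem~2]{CGKLL}:
under Gap-ETH, for every constant $\eta>0$, no FPT algorithm achieves
$1+2/e-\eta$ for $k$-median or $1+8/e-\eta$ for $k$-means.

For capacitated $k$-median, the best known polynomial-time ratio without
violations is $O(\log k)$; see~\cite{ABMMW} and the recent account
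in~\cite{DL}. In FPT time, Adamczyk et al.~\cite{ABMMW} obtained $7+\eps$.
Cohen-Addad and Li~\cite{CL} improved this to $3+\eps$ and obtained $9+\eps$
for capacitated $k$-means. Dai, Li and Peng~\cite{DLP} extended the ratio
$3+\eps$ to all monotone symmetric norms. In that generality the factor $3$ is
tight, because the $k$-center objective is included. The survey of Feldmann,
Karthik, Lee and Manurangsi asks~\cite[Open Question~10]{FKLM}:
\begin{quote}
Does Capacitated $k$-Median admit an $(1+2/e)$-approximation algorithm in FPT
time with parameter $k$?
\end{quote}

Other constraints have similar gaps. In \emph{matroid median}, the open
facilities must be independent in a matroid of rank $k$. The authors
of~\cite{CGKLL} gave an FPT $(2+\eps)$-approximation and posed the gap to
$1+2/e$ as an open problem. For $q$ matroids they obtained $3-2/(q+1)+\eps$.
Goyal, Jaiswal and Kumar~\cite{GJK} obtained $3+\eps$ for the median and
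$9+\eps$ for the means objective under a range of assignment constraints,
including lower bounds on cluster sizes. Their ratios improve to $2+\eps$ and
$4+\eps$ when $C\subseteq F$. Bandyapadhyay, Fomin and Simonov~\cite{BFS}
obtained $3+\eps$ and $9+\eps$ for fair clustering.

\subsection{New results}

Throughout, $z\ge1$ and $q\ge1$ are fixed integers, and hidden constants may
depend on them. The input includes $q$ matroids on $F$, given by independence
oracles. To impose no matroid constraint, use the free matroid.

\begin{theorem}\label{thm:main}
Consider the problem above, with the open facilities required to be independent
in all $q$ matroids, and with any one of the following constraints.
\begin{enumerate}
\item[(i)] \emph{Capacities:} each open facility $f$ serves at most
$\mathrm{cap}(f)$ clients.
\item[(ii)] \emph{Lower bounds:} each open facility $f$ serves at least
$\mathrm{low}(f)$ clients.
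\item[(iii)] \emph{Fairness, with or without capacities:} we are given possibly
overlapping classes of clients, and a rational interval for each class. In
every cluster, the fraction of clients from each class must lie in its
interval.
\end{enumerate}
There is a deterministic algorithm that, on every feasible instance, returns a
feasible solution of cost at most $1+(3^z-1)/e$ times the optimum. It runs in
time $2^{k^{O(1)}}N^{O(1)}$ in cases (i) and (ii). In case (iii) it runs in
time $2^{(k\Gamma)^{O(1)}}N^{O(1)}$, where $\Gamma$ is the number of distinct
class-membership patterns among the clients.
\end{theorem}

\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Problem & Previous FPT ratio & Theorem~\ref{thm:main}\\
\midrule
Capacitated $k$-median & $3+\eps$ \cite{CL} & $1+2/e\approx1.736$\\
Capacitated $k$-means & $9+\eps$ \cite{CL} & $1+8/e\approx3.943$\\
Matroid median & $2+\eps$ \cite{CGKLL} & $1+2/e$\\
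$q$-matroid median & $3-\frac{2}{q+1}+\eps$ \cite{CGKLL} & $1+2/e$\\
Uniform lower bounds (median, means) & $3+\eps$, $9+\eps$ \cite{GJK}
 & $1+2/e$, $1+8/e$\\
Fairness (median, means) & $3+\eps$, $9+\eps$ \cite{BFS} & $1+2/e$, $1+8/e$\\
\bottomrule
\end{tabular}
\end{center}

In the last row, both results use the parameter $k+\Gamma$. Each problem in the
table contains the unconstrained problem, so all the new ratios are optimal
under Gap-ETH by the lower bound of~\cite{CGKLL}. Our dependence on $k$ is
larger than in the earlier algorithms. We do not address whether capacitated
$k$-median has a constant-factor approximation in polynomial time.

Theorem~\ref{thm:main} follows from one general statement. Suppose that each
facility has a rational \emph{priority} $u(f)$, and that $C$ is partitioned
into \emph{groups} $C_1,\dots,C_\Gamma$. A tuple $s\in F^k$ is
\emph{admissible} if its entries are distinct and form an independent set in
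all $q$ matroids. The \emph{count matrix} of an assignment $\sigma:C\to[k]$ is
$(|\sigma^{-1}(i)\cap C_\gamma|)_{i\in[k],\gamma\in[\Gamma]}$. Put
\[
 \cost(s,\sigma)=\sum_{c\in C}d(c,s_{\sigma(c)})^z,
 \qquad \beta=(1-1/k)^k .
\]

\begin{theorem}\label{thm:list}
For rational $\eps\in(0,1]$, one can deterministically compute, in time
\[
 2^{O(\Gamma k^5\eps^{-4z-2}\log(2k/\eps))}N^{O(1)},
\]
a list of admissible $k$-tuples with the following property. For every
admissible $o\in F^k$ and every surjective $\sigma:C\to[k]$, there are a tuple
$s$ in the list and an assignment $\sigma'$ with the same count matrix as
$\sigma$ such that $u(s_i)\ge u(o_i)$ for all $i$ and
\[
 \cost(s,\sigma')\le\bigl(1+(3^z-1)\beta+\eps\bigr)\cost(o,\sigma).
\]
\end{theorem}

\subsection{The method and its sources}

We begin as in~\cite{CGKLL,CL} by confining each optimal center to a small
ball. Choosing arbitrary centers in these balls loses a factor of about $3^z$.
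Without capacities, the saving over this worst case is submodular, and
recovering a $1-1/e$ fraction of it gives the optimal ratio~\cite{CGKLL}. That
argument lets every client move to its nearest center, which capacities forbid.

We therefore put a Lagrangian price on the load of each cluster. For fixed
prices, the saving is again a coverage function. However, the prices that
certify the assignment cost depend on the centers we choose. We thus seek one
tuple of centers that is good for \emph{all} prices. A net reduces this to a
number of objectives that depends only on $k$, $\Gamma$ and $\eps$. The
multi-objective algorithm of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ} is too
slow here, because its exponent of $N$ grows with the number of objectives.

To solve the simultaneous problem we adapt the branch-or-exchange principle
that Kar, Saha and Sahu~\cite{KSS} use for Max $k$-Weight CSP, building on Jain
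et al.~\cite{JKPSSSU}. Their search computes a short list of top candidates and
heavy interactions. If the unknown optimum meets the list, a branch makes
progress. Otherwise its interactions with the candidates are light, and its
elements can be exchanged, at a small loss, for candidates that use no more of
the budget.

Our short list consists of linear tests. If an optimal center interacts heavily
with a test, we branch on that test and improve a fractional model of the
optimum. If all interactions are light, we exchange the optimal centers one by
one for candidates of no lower priority. We bound the depth of the search by
the squared-distance potential from weak regularity and
boosting~\cite{FK,TTV}.

Section~\ref{sec:exchange} gives this search, and Section~\ref{sec:prices}
handles the prices. Neither section uses the metric. Section~\ref{sec:metric}
reduces metric instances to their setting, and Section~\ref{sec:finish} proves
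the theorems. We write $x^+=\max\{x,0\}$ and $B+f=B\cup\{f\}$.

\section{Branch or exchange}\label{sec:exchange}

\begin{definition}
A \emph{level system} consists of an integer $L\ge1$, nonempty sets
$F_1,\dots,F_k\subseteq F$ that may overlap, and the following data for each
client $c$:
\begin{itemize}
\item a rational weight $\mu(c)\ge0$;
\item a rational base cost $b_i(c)$ for each $i\in[k]$;
\item a level $G_{i,f}(c)\in\{0,\dots,L\}$ for each $i\in[k]$ and $f\in F_i$.
\end{itemize}
Put $\mathcal F=F_1\times\dots\times F_k$, and write
$\mu(S)=\sum_{c\in S}\mu(c)$. A \emph{toll vector} $\lambda$ consists of
integers $\lambda_i(c)\in\{0,\dots,L\}$ for $i\in[k]$ and $c\in C$. It defines
the objective
\[
 \Phi_\lambda(s)=\sum_{c\in C}\mu(c)
 \max_{i\in[k]}\bigl(G_{i,s_i}(c)-\lambda_i(c)\bigr)^+
 \qquad(s\in\mathcal F).
\]
\end{definition}

The base costs are not used until Section~\ref{sec:prices}. In these two
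sections, $N$ includes the encoding length of the level system.

\begin{proposition}\label{prop:exchange}
Given a level system and a set $\Lambda$ of $m\ge1$ toll vectors, one can
compute in time $(2^{k^2}m)^{O(k^3L^2)}N^{O(1)}$ a list of admissible tuples in
$\mathcal F$ with the following property. For every admissible
$o\in\mathcal F$, some $s$ in the list satisfies $u(s_i)\ge u(o_i)$ for all $i$
and
\[
 \Phi_\lambda(s)\ge(1-\beta)\Phi_\lambda(o)-\mu(C)
 \qquad\text{for all }\lambda\in\Lambda .
\]
\end{proposition}

To preserve admissibility and priorities we use representative sets of the kind
constructed by Huang and Ward~\cite{HW}. We include a proof.

\begin{lemma}\label{lem:rep}
Given $P\subseteq F$, one can compute in time $2^{O(k)}N^{O(1)}$ a set
$\Rep(P)\subseteq P$ of size $2^{O(k)}$ with the following property. Suppose
that $B\subseteq F$, $|B|=k-1$, $f^*\in P\setminus B$, and $B+f^*$ is
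independent in all the matroids. Then there is $f\in\Rep(P)\setminus B$ with
$u(f)\ge u(f^*)$ such that $B+f$ is independent in all the matroids.
\end{lemma}

\begin{proof}
Write $\spn_j$ for the span in the $j$th matroid. We use a recursion whose
state is $(J_1,\dots,J_q)$, where $J_j$ is independent in the $j$th matroid.
Initially all $J_j$ are empty. Call $f\in P$ \emph{eligible} if
$f\notin\spn_j(J_j)$ for every $j$. If no element is eligible, return.
Otherwise add an eligible $f$ of maximum priority to $\Rep(P)$. Then, for each
$j$ with $|J_j|<k-1$, recurse with $J_j$ replaced by $J_j+f$. The depth is at
most $q(k-1)$ and each call has at most $q$ children. This gives the size and
time bounds.

Consider a call with $J_j\subseteq\spn_j(B)$ for all $j$, such as the initial
call. Here $f^*$ is eligible, so the call picks some $f$ with $u(f)\ge u(f^*)$.
If $f\notin\spn_j(B)$ for all $j$, we are done. Otherwise, for some $j$, the
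set $J_j+f$ is an independent subset of $\spn_j(B)$. Hence $|J_j|+1\le k-1$, so
the corresponding child call exists, and it satisfies the same condition. The
recursion is finite, so we eventually find the required $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
Put
\[
 \Omega=C\times[L],\qquad W=L\mu(C),\qquad \tau=\frac1{2kL},\qquad
 T=\frac{k}{\tau^2}=4k^3L^2 .
\]
For real functions on $\Omega$, let
$\ip{x}{x'}=\sum_{(c,t)\in\Omega}\mu(c)x(c,t)x'(c,t)$ and $\|x\|^2=\ip{x}{x}$.
A function with values in $[0,1]$ has $\|x\|^2\le W$. We use the convention
that $x(c,t)=0$ for $t>L$.

\medskip\noindent\textbf{Models.}
A \emph{model} is a tuple $y=(y_1,\dots,y_k)$ of functions $\Omega\to[0,1]$.
For $f\in F_i$, let $X_{i,f}(c,t)$ be $1$ if $t\le G_{i,f}(c)$ and $0$
otherwise. Define
\[
 \Psi_\lambda(y)=\sum_{(c,t)\in\Omega}\mu(c)
 \Bigl(1-\prod_{j=1}^k\bigl(1-y_j(c,t+\lambda_j(c))\bigr)\Bigr).
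\]
If $y_j=X_{j,s_j}$ for all $j$, the outer bracket is the indicator of
$t\le\max_j(G_{j,s_j}(c)-\lambda_j(c))$. Therefore
\begin{equation}\label{eq:integral}
 \Psi_\lambda(X_{1,s_1},\dots,X_{k,s_k})=\Phi_\lambda(s).
\end{equation}

For a model $y$, put $Y_\lambda(c,t)=\sum_j y_j(c,t+\lambda_j(c))$. We define
two functions $\nabla^y_{i,\lambda},\psi^y_{i,\lambda}:\Omega\to[0,1]$. Both
vanish when $t\le\lambda_i(c)$. For $t>\lambda_i(c)$, let
\begin{align*}
 \nabla^y_{i,\lambda}(c,t)
 &=\prod_{j\ne i}\bigl(1-y_j(c,t-\lambda_i(c)+\lambda_j(c))\bigr),\\
 \psi^y_{i,\lambda}(c,t)
 &=\mathbf 1\bigl[Y_\lambda(c,t-\lambda_i(c))<1\bigr].
\end{align*}
Shifting the summation index by $\lambda_i(c)$ gives two identities. First, if
the model $y'$ differs from $y$ only in its $i$th entry, then
\begin{equation}\label{eq:affine}
 \Psi_\lambda(y')-\Psi_\lambda(y)=\ip{y'_i-y_i}{\nabla^y_{i,\lambda}} .
\end{equation}
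Second, for every function $x$ on $\Omega$,
\begin{equation}\label{eq:psi}
 \ip{x}{\psi^y_{i,\lambda}}
 =\sum_{(c,t)\in\Omega:\,Y_\lambda(c,t)<1}\mu(c)\,x(c,t+\lambda_i(c)).
\end{equation}

\medskip\noindent\textbf{The algorithm.}
A \emph{test} is a pair $(i,\varphi)$ with $i\in[k]$ and
$\varphi:\Omega\to[0,1]$. We explore a tree of depth $T$ whose nodes are
labeled by models. The root has the zero model. At a node with model $y$, do
the following.
\begin{enumerate}
\item Record the tests $(i,\psi^y_{i,\lambda})$ for all $i\in[k]$ and
$\lambda\in\Lambda$.
\item \emph{Exchange.} Generate sequences of facilities, starting with the
empty sequence. For each generated sequence $(s_1,\dots,s_{i-1})$ with
$i\le k$, form the hybrid model
\[
 \hat y=(X_{1,s_1},\dots,X_{i-1,s_{i-1}},y_i,\dots,y_k).
\]
Record the tests $(i,\nabla^{\hat y}_{i,\lambda})$ for all
$\lambda\in\Lambda$, and compute
\begin{equation}\label{eq:pass}
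 P=\bigl\{f\in F_i:\ip{X_{i,f}-y_i}{\nabla^{\hat y}_{i,\lambda}}\ge-\tau W
 \text{ for all }\lambda\in\Lambda\bigr\}.
\end{equation}
Generate $(s_1,\dots,s_{i-1},f)$ for every $f\in\Rep(P)$. Output every
generated sequence of length $k$ that is admissible.
\item \emph{Branch.} If the node has depth less than $T$, create a child for
each test $(i,\varphi)$ recorded at this node and each sign $\xi\in\{-1,1\}$.
Its model is obtained from $y$ by replacing $y_i$ with $y_i+\xi\tau\varphi$,
clipped pointwise to $[0,1]$.
\end{enumerate}

A node generates $2^{O(k^2)}$ sequences, so it has $2^{O(k^2)}m$ tests and
children. The tree therefore has $(2^{k^2}m)^{O(T)}$ nodes. Since $1/\tau$ is
an integer, induction shows that all model values at depth $r$ are integer
multiples of $\tau^{(k+1)^r}$. Their bit length is $O((k+1)^T\log(1/\tau))$, so
exact arithmetic fits within the stated time.

\medskip\noindent\textbf{Some node has only light tests.}
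Fix an admissible $o\in\mathcal F$. A test $(i,\varphi)$ recorded at a node
with model $y$ is \emph{heavy} if $|\ip{X_{i,o_i}-y_i}{\varphi}|>\tau W$, and
\emph{light} otherwise. Consider the nonnegative potential
\[
 E(y)=\sum_{i=1}^k\|X_{i,o_i}-y_i\|^2 ,
\]
which is at most $kW$ at the root. If the current node has a heavy test
$(i,\varphi)$, move to the child $y'$ given by this test and the sign of
$\ip{X_{i,o_i}-y_i}{\varphi}$. Clipping does not increase the pointwise
distance to $X_{i,o_i}$. Hence
\[
 E(y')\le E(y)-2\tau|\ip{X_{i,o_i}-y_i}{\varphi}|+\tau^2\|\varphi\|^2
 <E(y)-\tau^2W .
\]
After $T$ such moves the potential would be less than $kW-T\tau^2W=0$. Thus
there is a node at which every recorded test is light. Fix this node and its
model $y$.

\medskip\noindent\textbf{Exchanging the centers.}
We construct $s_1,\dots,s_k$ in order. We maintain that $(s_1,\dots,s_{i-1})$
is generated at this node and that $(s_1,\dots,s_{i-1},o_i,\dots,o_k)$ is
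admissible. This holds for $i=1$.

The tests recorded for $(s_1,\dots,s_{i-1})$ are light, so $o_i$ belongs to the
set $P$ in~\eqref{eq:pass}. Apply Lemma~\ref{lem:rep} with $f^*=o_i$ and
$B=\{s_1,\dots,s_{i-1},o_{i+1},\dots,o_k\}$. It gives $s_i\in\Rep(P)$ with
$u(s_i)\ge u(o_i)$ that maintains the invariant. The final tuple $s$ is
therefore output.

Now fix any $\lambda\in\Lambda$. By~\eqref{eq:affine} and~\eqref{eq:pass},
replacing $y_i$ by $X_{i,s_i}$ in the $i$th hybrid model decreases
$\Psi_\lambda$ by at most $\tau W$. Summing over $i$ and
using~\eqref{eq:integral} gives
\begin{equation}\label{eq:first}
 \Phi_\lambda(s)\ge\Psi_\lambda(y)-k\tau W .
\end{equation}

\medskip\noindent\textbf{Comparing the model with $o$.}
If $a_1,\dots,a_k\in[0,1]$ have sum $Y$, then
\[
 1-\prod_j(1-a_j)\ge1-(1-Y/k)^k\ge(1-\beta)\min\{1,Y\}.
\]
The first step is the AM--GM inequality. The second holds because
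$1-(1-Y/k)^k$ is concave and increasing on $[0,k]$, with values $0$ at $Y=0$
and $1-\beta$ at $Y=1$. Consequently,
\begin{equation}\label{eq:second}
 \Psi_\lambda(y)\ge(1-\beta)Z,\qquad\text{where }
 Z=\sum_{(c,t)\in\Omega}\mu(c)\min\{1,Y_\lambda(c,t)\}.
\end{equation}
On the other hand,
$\Phi_\lambda(o)=\sum_{(c,t)}\mu(c)\max_iX_{i,o_i}(c,t+\lambda_i(c))$. Bound
the maximum by $1$ where $Y_\lambda\ge1$, and by the sum over $i$ elsewhere.
Using~\eqref{eq:psi} and the lightness of the tests from Step~1, we obtain
\begin{equation}\label{eq:third}
\begin{aligned}
 \Phi_\lambda(o)
 &\le\sum_{(c,t):\,Y_\lambda(c,t)\ge1}\mu(c)
   +\sum_i\ip{X_{i,o_i}}{\psi^y_{i,\lambda}}\\
 &\le\sum_{(c,t):\,Y_\lambda(c,t)\ge1}\mu(c)
   +\sum_i\ip{y_i}{\psi^y_{i,\lambda}}+k\tau W
 \;=\;Z+k\tau W .
\end{aligned}
\end{equation}
Together, \eqref{eq:first}--\eqref{eq:third} give
$\Phi_\lambda(s)\ge(1-\beta)\Phi_\lambda(o)-2k\tau W$. Finally,
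$2k\tau W=\mu(C)$.
\end{proof}

\section{Preserving cluster sizes exactly}\label{sec:prices}

Fix a level system. A \emph{cost table} is an array
$a=(a_i(c))_{i\in[k],c\in C}$. For an assignment $\sigma$, write
$a(\sigma)=\sum_ca_{\sigma(c)}(c)$. The base costs form a table $b$, and each
$s\in\mathcal F$ defines the table
\[
 h^s_i(c)=b_i(c)-\mu(c)G_{i,s_i}(c).
\]
For a \emph{price matrix} $p\in\mathbb R^{k\times\Gamma}$, write
$p_i(c)=p_{i\gamma}$ when $c\in C_\gamma$. The \emph{saving} of $s$ at prices
$p$ is
\[
 I_p(s)=\sum_{c\in C}\Bigl(\min_i\bigl(b_i(c)+p_i(c)\bigr)
 -\min_i\bigl(h^s_i(c)+p_i(c)\bigr)\Bigr).
\]
The next lemma approximates all these functions by a bounded family. It needs
no bound on the prices or on the base costs.

\begin{lemma}\label{lem:net}
One can compute, in time $(2kL)^{O(k^2\Gamma)}N^{O(1)}$, a set $\Lambda$ of at
most $(k^2L)^{k^2\Gamma}$ toll vectors with the following property. For every
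price matrix $p$ there is $\lambda\in\Lambda$ such that
\[
 |I_p(s)-\Phi_\lambda(s)|\le2\mu(C)\qquad\text{for all }s\in\mathcal F .
\]
\end{lemma}

\begin{proof}
For $i,j\in[k]$, $\gamma\in[\Gamma]$ and $x\in\mathbb R$, define a vector
indexed by $C_\gamma$:
\[
 \kappa^x_{ij\gamma}(c)
 =\bigl|\{t\in[L]:t\mu(c)\le b_i(c)-b_j(c)+x\}\bigr| .
\]
Fix $i,j,\gamma$. These vectors are coordinatewise nondecreasing in $x$. They
change at no more than $L|C_\gamma|$ explicitly known values of $x$, so we can
list them all.

The \emph{mass} of such a vector $\kappa$ is
$\sum_{c\in C_\gamma}\mu(c)\kappa(c)$, and lies in $[0,L\mu(C_\gamma)]$. Cover
this range by $k^2L$ closed intervals of length $\mu(C_\gamma)/k^2$. For each
interval that contains the mass of some vector, keep one such vector. Any two
of the vectors are coordinatewise comparable, so their weighted $\ell_1$
distance is the difference of their masses. Hence, for every $x$, some kept
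vector $\tilde\kappa$ satisfies
\begin{equation}\label{eq:chain}
 \sum_{c\in C_\gamma}\mu(c)\,|\kappa^x_{ij\gamma}(c)-\tilde\kappa(c)|
 \le\mu(C_\gamma)/k^2 .
\end{equation}
For every way of choosing one kept vector $\tilde\kappa_{ij\gamma}$ per triple
$(i,j,\gamma)$, put into $\Lambda$ the toll vector
\[
 \lambda_i(c)=\max_j\tilde\kappa_{ij\gamma}(c)\qquad(c\in C_\gamma).
\]
This gives the size and time bounds.

Now fix $p$, and define
\[
 \pi_i(c)=b_i(c)+p_i(c)-\min_j\bigl(b_j(c)+p_j(c)\bigr),\qquad
 \lambda^*_i(c)=\bigl|\{t\in[L]:t\mu(c)\le\pi_i(c)\}\bigr| .
\]
Client $c$ contributes $\max_i(\mu(c)G_{i,s_i}(c)-\pi_i(c))$ to $I_p(s)$. Since
$\min_i\pi_i(c)=0$, this maximum is nonnegative, so it equals
$\max_i(\mu(c)G_{i,s_i}(c)-\pi_i(c))^+$. For every $g\in\{0,\dots,L\}$,
\[
 0\le\mu(c)\bigl(g-\lambda^*_i(c)\bigr)^+-\bigl(\mu(c)g-\pi_i(c)\bigr)^+
 \le\mu(c).
\]
Indeed, if $\lambda^*_i(c)=L$, both terms are zero. Otherwise
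$\lambda_i^*(c)\mu(c)\le\pi_i(c)<(\lambda_i^*(c)+1)\mu(c)$. It follows that
$|I_p(s)-\Phi_{\lambda^*}(s)|\le\mu(C)$ for all $s$.

For $c\in C_\gamma$ we have
$\lambda^*_i(c)=\max_j\kappa_{ij\gamma}^{\,p_{i\gamma}-p_{j\gamma}}(c)$. For
each triple $(i,j,\gamma)$, choose a kept vector satisfying~\eqref{eq:chain}
with $x=p_{i\gamma}-p_{j\gamma}$. Let $\lambda\in\Lambda$ be the resulting toll
vector. Then, for all $s$,
\[
 |\Phi_\lambda(s)-\Phi_{\lambda^*}(s)|
 \le\sum_c\mu(c)\max_i|\lambda_i(c)-\lambda^*_i(c)|
 \le\sum_{i,j,\gamma}\frac{\mu(C_\gamma)}{k^2}=\mu(C).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:transport}
Given a level system, one can compute in time
$2^{O(\Gamma k^5L^2\log(2kL))}N^{O(1)}$ a list of admissible tuples in
$\mathcal F$ with the following property. For every admissible
$o\in\mathcal F$ and every assignment $\sigma$, there are a tuple $s$ in the
list and an assignment $\sigma'$ with the same count matrix as $\sigma$ such
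that $u(s_i)\ge u(o_i)$ for all $i$ and
\[
 h^s(\sigma')\le\beta\,b(\sigma)+(1-\beta)\,h^o(\sigma)+5\mu(C).
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:exchange} to the set $\Lambda$ from
Lemma~\ref{lem:net}. This takes the stated time. Let $s$ be the tuple provided
for $o$. For any price matrix $p$, with $\lambda$ chosen as in
Lemma~\ref{lem:net},
\begin{equation}\label{eq:allprices}
 I_p(s)\ge\Phi_\lambda(s)-2\mu(C)
 \ge(1-\beta)\Phi_\lambda(o)-3\mu(C)
 \ge(1-\beta)I_p(o)-5\mu(C).
\end{equation}

Let $\nu$ be the count matrix of $\sigma$. For a cost table $a$, consider the
linear program
\[
 \min\Bigl\{\sum_{c,i}a_i(c)x_{ci}\ :\ x\ge0,\quad
 \sum_ix_{ci}=1\ \ \forall c,\quad
 \sum_{c\in C_\gamma}x_{ci}=\nu_{i\gamma}\ \ \forall i,\gamma\Bigr\}.
\]
This is a feasible transportation problem with integer supplies and demands. It
therefore has an integral optimum, which is an assignment with count matrix
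$\nu$. The dual maximizes $\sum_cv_c-\sum_{i,\gamma}\nu_{i\gamma}p_{i\gamma}$
subject to $v_c\le a_i(c)+p_i(c)$ for all $c,i$. By strong duality, the optimum
equals $\max_pD_p(a)$, where
\[
 D_p(a)=\sum_c\min_i\bigl(a_i(c)+p_i(c)\bigr)
 -\sum_{i,\gamma}\nu_{i\gamma}p_{i\gamma}.
\]
In particular, $D_p(a)\le a(\sigma)$ for all $a$ and $p$.

Choose an integral primal optimum $\sigma'$ and optimal prices $p$ for the
table $h^s$. By definition, $D_p(h^s)=D_p(b)-I_p(s)$ and
$D_p(h^o)=D_p(b)-I_p(o)$. Thus~\eqref{eq:allprices} gives
\begin{align*}
 h^s(\sigma')=D_p(b)-I_p(s)
 &\le D_p(b)-(1-\beta)I_p(o)+5\mu(C)\\
 &=\beta D_p(b)+(1-\beta)D_p(h^o)+5\mu(C)\\
 &\le\beta\,b(\sigma)+(1-\beta)\,h^o(\sigma)+5\mu(C).\qedhere
\end{align*}
\end{proof}

The matrix $\nu$ appears only in the analysis. The algorithm never guesses the
cluster sizes.

\section{From metrics to level systems}\label{sec:metric}

We allow distinct points at distance zero. Distances are rational, and by
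scaling we may assume that they are integers. For nonempty $A\subseteq F$, let
$U(A)=\sum_cd(c,A)^z$ be its unconstrained cost. We first find a set of
\emph{anchors} by a standard local search, in the style of~\cite{KPR}.

\begin{lemma}\label{lem:anchors}
In polynomial time one can compute $A\subseteq F$ with $|A|\le(4\cdot3^z+1)k$
such that $U(A)\le2U(O)$ for every nonempty $O\subseteq F$ with $|O|\le k$.
\end{lemma}

\begin{proof}
Put $K=(4\cdot3^z+1)k$. If $|F|\le K$, take $A=F$. Otherwise start with any $K$
facilities. While $U(A)>0$ and swapping one member of $A$ for a facility
outside $A$ reduces the cost to at most $(1-\frac1{4k})U(A)$, make such a swap.
Costs are integers of polynomial bit length, so there are polynomially many
swaps.

Suppose that the final set has $U(A)>2U(O)$. Considering each client separately
gives
\[
 \sum_{f\in O}\bigl(U(A)-U(A+f)\bigr)\ge U(A)-U(O)>U(A)/2 .
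\]
Hence some $f\in O\setminus A$ has $U(A+f)<(1-\frac1{2k})U(A)$.

Let $A_0\subseteq A$ consist of one nearest member of $A$ for each member of
$O$. Then $|A_0|\le k$ and $d(c,A_0)\le2d(c,O)+d(c,A)$ for every client $c$. By
convexity,
\[
 U(A_0)\le3^{z-1}\bigl(2U(O)+U(A)\bigr)\le3^zU(A).
\]
Assign every client to a nearest member of $A+f$. Deleting a facility
$a\in A\setminus A_0$ raises the cost by at most the sum of $d(c,A_0)^z$ over
the clients assigned to $a$. There are at least $4\cdot3^zk$ choices of $a$,
and their client sets are disjoint. So some deletion raises the cost by at most
$U(A)/(4k)$. Swapping this $a$ for $f$ contradicts termination.
\end{proof}

\begin{proposition}\label{prop:local}
Let $1/\delta\ge6$ be an integer, and let $L=2^z\delta^{-2z-1}$. In time
$\delta^{-O(k^2)}N^{O(1)}$ one can construct a family of level systems with
this value of $L$, each satisfying
\begin{equation}\label{eq:dominates}
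 h^s_i(c)\ge d(c,s_i)^z\qquad(s\in\mathcal F,\ i\in[k],\ c\in C),
\end{equation}
such that the following holds. For every $o\in F^k$ and every surjective
$\sigma:C\to[k]$, with $V=\cost(o,\sigma)$, some system in the family has
$o\in\mathcal F$ and
\begin{enumerate}
\item[(a)] $\mu(C)\le2\delta V$;
\item[(b)] $b(\sigma)\le3^z(1+8\delta)^zV$;
\item[(c)] $h^o(\sigma)\le(1+8\delta)^zV+\mu(C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n=|C|$, and compute $A$ by Lemma~\ref{lem:anchors}.

\medskip\noindent\textbf{Possible leaders.}
We use a deterministic substitute for the distance-weighted sampling
of~\cite{GJK}. A \emph{ball} is a set $\{c\in C:d(c,f)\le r\}$ with $f\in F$.
There are at most $n|F|$ distinct nonempty balls. Put
$\theta=\delta^{z+2}/(4k)$. Call a ball \emph{large} if the sum of $d(c,A)^z$
over its clients is positive and at least $\theta U(A)$.

Consider any nonempty collection of large balls. A client drawn with
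probability $d(c,A)^z/U(A)$ lies in at least a $\theta$ fraction of them in
expectation, so some client lies in at least that fraction. The greedy
algorithm therefore finds a set $H\subseteq C$ of size $O(\theta^{-1}\log N)$
that meets every large ball.

\medskip\noindent\textbf{The family.}
Enumerate all combinations of the following choices.
\begin{enumerate}
\item One value $\Delta\in\{d(c,f):c\in C,\ f\in F\}$.
\item For each $i\in[k]$, a \emph{leader} $\ell_i\in A\cup H$ and a radius
$R_i\le4n\Delta$ of the form $(1+\delta)^j\delta\Delta/(kn)$, where $j\ge0$ is
an integer. If $\Delta=0$, the only radius is $0$.
\item For each $i\in[k]$ and $a\in A$, one of the $2/\delta$ consecutive closed
intervals of length $\delta R_i$ that cover
$[d(a,\ell_i)-R_i,\ d(a,\ell_i)+R_i]$.
\end{enumerate}
Let $F_i$ consist of the facilities $f$ such that $d(f,\ell_i)\le R_i$ and, for
every $a\in A$, the distance $d(a,f)$ lies in the interval chosen for $(i,a)$.
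Discard the combination if some $F_i$ is empty. For $f,f'\in F_i$ we have
\begin{equation}\label{eq:close}
 d(f,f')\le2R_i,\qquad |d(a,f)-d(a,f')|\le\delta R_i\quad(a\in A).
\end{equation}
Define the level system by
\begin{gather*}
 \mu(c)=\delta\,d(c,A)^z,\qquad b_i(c)=\max_{f\in F_i}d(c,f)^z,\\
 G_{i,f}(c)=\max\bigl\{g\in\{0,\dots,L\}:b_i(c)-g\mu(c)\ge d(c,f)^z\bigr\}.
\end{gather*}
The last set contains $0$, and~\eqref{eq:dominates} holds by definition.

The number of combinations is at most
\[
 n|F|\cdot\bigl((k/\delta)^{O(1)}\log^2N\bigr)^k\cdot(2/\delta)^{k|A|}.
\]
Since $|A|=O(k)$ and $(\ln N)^{2k}\le(2k)!\,N$, this is
$\delta^{-O(k^2)}N^{O(1)}$. Each system is constructed in time polynomial in
$N$ and $1/\delta$.

\medskip\noindent\textbf{The right choices.}
Fix $o$ and $\sigma$. Lemma~\ref{lem:anchors} gives $U(A)\le2V$, which
proves~(a). Let $n_i=|\sigma^{-1}(i)|\ge1$. We claim that some enumerated
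leaders and radii satisfy
\begin{equation}\label{eq:radii}
 d(o_i,\ell_i)\le R_i\quad(i\in[k]),\qquad
 \sum_in_iR_i^z\le(1+6\delta)^zV .
\end{equation}
Take $\Delta=\max_cd(c,o_{\sigma(c)})$. If $V=0$, then $\Delta=U(A)=0$. Each
$o_i$ is then at distance zero from a client, and hence from an anchor. These
anchors and $R_i=0$ satisfy~\eqref{eq:radii}.

Suppose that $V>0$. Put
\[
 V_i=\sum_{c\in\sigma^{-1}(i)}d(c,o_i)^z,\qquad
 r_i=\Bigl(\frac{V_i+\delta V/k}{n_i}\Bigr)^{1/z}>0 .
\]
By Markov's inequality, at most $n_i/(1+\delta)$ clients of $\sigma^{-1}(i)$
are farther than $(1+\delta)r_i$ from $o_i$. So the ball of radius
$(1+\delta)r_i$ around $o_i$ contains at least $\delta n_i/2$ clients. If
$d(o_i,A)>(1+2\delta)r_i$, each of them has $d(c,A)>\delta r_i$. The ball is
then large, because
\[
 \frac{\delta n_i}{2}(\delta r_i)^z\ge\frac{\delta^{z+2}V}{2k}\ge\theta U(A),
\]
and so it meets $H$. In either case some $\ell_i\in A\cup H$ has
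$d(o_i,\ell_i)\le(1+2\delta)r_i$.

From $\Delta^z\le V\le n\Delta^z$ we get
$\delta\Delta/(kn)\le r_i\le2n\Delta$. Hence some enumerated radius satisfies
\[
 (1+2\delta)r_i\le R_i\le(1+\delta)(1+2\delta)r_i\le(1+4\delta)r_i .
\]
For these radii,
$\sum_in_iR_i^z\le(1+4\delta)^z(1+\delta)V\le(1+6\delta)^zV$. This
proves~\eqref{eq:radii}.

Since $d(o_i,\ell_i)\le R_i$, we can choose for each $(i,a)$ an interval
containing $d(a,o_i)$. The resulting system has $o\in\mathcal F$.

\medskip\noindent\textbf{Proof of (b).}
Consider a client $c$, and write $i=\sigma(c)$ and $x=d(c,o_i)$.
By~\eqref{eq:close}, every $f\in F_i$ has $d(c,f)\le x+2R_i$. Thus
$b_i(c)\le(x+2R_i)^z$. Minkowski's inequality over all clients
and~\eqref{eq:radii} give
\[
 b(\sigma)^{1/z}\le\bigl(1+2(1+6\delta)\bigr)V^{1/z}=3(1+4\delta)V^{1/z}.
\]

\medskip\noindent\textbf{Proof of (c).}
With the same notation, we show that
\begin{equation}\label{eq:client}
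 h^o_i(c)\le\bigl((1+2\delta)x+3\delta R_i\bigr)^z+\mu(c).
\end{equation}
There are three cases. The first two use only $h^o_i(c)\le b_i(c)$.
\begin{itemize}
\item Suppose that $d(c,A)\le\delta R_i$, and let $a$ be an anchor nearest to
$c$. By~\eqref{eq:close}, every $f\in F_i$ has
\[
 d(c,f)\le\delta R_i+d(a,f)\le2\delta R_i+d(a,o_i)\le x+3\delta R_i .
\]
\item Suppose that $R_i\le\delta x$. Then every $f\in F_i$ has
$d(c,f)\le x+2R_i\le(1+2\delta)x$.
\item Otherwise $x<R_i/\delta$ and $R_i<d(c,A)/\delta$. Then
\[
 b_i(c)\le(x+2R_i)^z\le(2R_i/\delta)^z
 \le\bigl(2d(c,A)/\delta^2\bigr)^z=L\mu(c).
\]
If $G_{i,o_i}(c)=L$, this gives $h^o_i(c)\le0$. If $G_{i,o_i}(c)<L$, maximality
of the level gives $h^o_i(c)<x^z+\mu(c)$.
\end{itemize}
Thus~\eqref{eq:client} holds. Sum it over all clients and apply Minkowski's
inequality and~\eqref{eq:radii}. Since $\delta\le1/6$,
\[
 h^o(\sigma)\le\bigl(1+2\delta+3\delta(1+6\delta)\bigr)^zV+\mu(C)
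 \le(1+8\delta)^zV+\mu(C).\qedhere
\]
\end{proof}

\section{Proofs of the theorems}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Set $\delta=1/\lceil(27^z+12)/\eps\rceil$. Construct the family of
Proposition~\ref{prop:local}, apply Proposition~\ref{prop:transport} to each
system, and output the union of the lists. Since $L=O(\eps^{-2z-1})$, the
running time is as stated.

Fix $o$ and $\sigma$, and put $V=\cost(o,\sigma)$ and
$\alpha=1+(3^z-1)\beta\le3^z$. Take the system that
Proposition~\ref{prop:local} provides for $(o,\sigma)$. Let $s$ and $\sigma'$
be given by Proposition~\ref{prop:transport} for this system. They satisfy the
conditions on priorities and counts. By~\eqref{eq:dominates} and (a)--(c),
\begin{align*}
 \cost(s,\sigma')\le h^s(\sigma')
 &\le\beta\,b(\sigma)+(1-\beta)\,h^o(\sigma)+5\mu(C)\\
 &\le\alpha(1+8\delta)^zV+6\mu(C)\\
 &\le\bigl(\alpha(1+8\delta)^z+12\delta\bigr)V .
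\end{align*}
Convexity gives $(1+8\delta)^z\le1+9^z\delta$ for $\delta\in[0,1]$. The last
expression is therefore at most
$(\alpha+(27^z+12)\delta)V\le(\alpha+\eps)V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Closing a facility that serves no client preserves feasibility. We run the
algorithm below for every number $k'\le k$ of open facilities and keep the best
answer. We may thus assume that some optimal solution is a pair $(o,\sigma)$
with $o\in F^k$ admissible and $\sigma$ surjective.

In case (i), use one group and $u=\mathrm{cap}$. In case (ii), use one group
and $u=-\mathrm{low}$. In case (iii), group the clients by their
class-membership pattern and use $u=\mathrm{cap}$, taking all capacities to be
$|C|$ if none are given. In every case, a pair $(s,\sigma')$ is feasible
whenever $s$ is admissible, $u(s_i)\ge u(o_i)$ for all $i$, and $\sigma'$ has
the same count matrix as $\sigma$.

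Apply Theorem~\ref{thm:list} with $\eps=1/(5k)$. We have
\[
 \beta\le e^{-1-1/(2k)}\le\frac1e\Bigl(1-\frac1{2k+1}\Bigr)
 \le\frac1e-\frac1{3ek}.
\]
Since $(3^z-1)/(3ek)\ge2/(3ek)>\eps$, it follows that
\[
 1+(3^z-1)\beta+\eps\le1+(3^z-1)/e .
\]
So some tuple in the list has a feasible assignment within the claimed ratio.
It remains to compute, for each listed tuple, a cheapest feasible assignment if
one exists, and to return the best solution found.

In cases (i) and (ii) this is a minimum-cost flow problem. In case (iii) we
proceed as in~\cite{BFS}. Take the linear program from the proof of
Proposition~\ref{prop:transport}, with $a_i(c)=d(c,s_i)^z$, and make the
$k\Gamma$ entries of $\nu$ integer variables. The capacity and fairness
constraints are linear inequalities in $\nu$. A mixed integer linear program
with $r$ integer variables can be solved in time $2^{r^{O(1)}}$ times a
polynomial in its length~\cite{Lenstra}. Once an optimal integral $\nu$ is
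known, a transportation computation gives an integral assignment of the same
cost. This proves the stated running times.
\end{proof}

\end{document}
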